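\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\w}{\mathrm w}
\newcommand{\wf}{\widetilde f}
\newcommand{\pf}{\noindent{\it Proof:} }

\begin{document}

\begin{center}
{\LARGE\bf Tangential bounds for homeomorphisms of the torus and a small divisor obstruction for rotation sets}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Let $f$ be a homeomorphism of the torus, homotopic to the identity, whose rotation set has interior. Its orbits are known to deviate boundedly across the supporting lines of the rotation set. We bound the deviation along these lines by an integral of Brjuno type, which compares the flatness of the boundary at a point with the arithmetic of that point. At a typical point where the boundary has order of contact $\gamma<2$ with its tangent, all deviations are bounded, and the exponent $2$ is optimal. We deduce that the realization of convex sets as rotation sets depends on the regularity of their boundaries. Almost every segment is an edge of a rotation set with contact of finite order at its ends, but this order cannot be less than $2$. In particular, there are explicit convex bodies of class $C^1$ almost no translate of which is a rotation set.
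\end{abstract}

\section{Introduction and main results}

Poincar\'e showed that the orbits of a lifted circle homeomorphism stay at bounded distance from those of a translation. On the two dimensional torus the rotation number becomes a convex set. Two questions have guided the theory: which convex sets occur, and how far do orbits stray from the linear motions that the set describes? We show that at the boundary of a rotation set with interior, both questions involve small divisors, although the maps are only continuous.

\medskip
{\bf Basic notation and some definitions:}
\begin{enumerate}
\item $f$ is a homeomorphism of $\T^2=\R^2/\Z^2$ homotopic to the identity, and $\wf$ is a lift of $f$ to the plane.
\item The rotation vector of an $f$-invariant probability $\mu$ is $\rho(\mu)=\int(\wf-\mathrm{id})\,d\mu$. These vectors form the rotation set $\rho(\wf)$ of Misiurewicz and Ziemian \cite{MZ}. It is compact and convex, it varies upper semicontinuously with $\wf$, and each extremal point is the rotation vector of an ergodic measure.
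\item Given $a\in\rho(\wf)$, the {\it deviation} of $x\in\T^2$ from $a$ is $D_n(x)=\wf^n(\widetilde x)-\widetilde x-na$, where $\widetilde x$ lifts $x$.
\item An {\it edge} of a convex set is a maximal nondegenerate segment in its boundary. A {\it vertex} is a point with several supporting lines.
\end{enumerate}

A rotation set is a point, a segment, or a set with interior. Deviations in the first two cases are studied in \cite{KT,Da,Ko}. We consider the third.

Kwapisz realized all rational polygons as rotation sets \cite{Kw1}, and also a set with infinitely many vertices \cite{Kw2}. Further examples are due to Boyland, de Carvalho and Hall \cite{BCH}. In the other direction, Le Calvez and Tal \cite{LT} proved that an edge of irrational slope has no rational point in its interior. As far as we know this is the only published restriction; see the discussion in \cite{GT}.

Addas-Zanata \cite{AZ} proved for $C^{1+\epsilon}$ diffeomorphisms that orbits deviate boundedly across every supporting line, and Le Calvez and Tal \cite{LT} extended this to homeomorphisms. It follows \cite{AZ} that $D_n$ is bounded on the support of any measure whose rotation vector $a$ is a vertex. At other extremal points the deviation along the tangent is not controlled, and it is unbounded in some examples of \cite{BCH}. Our main result bounds it.

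Let $s,z$ be orthonormal linear coordinates of the plane and let $\gamma>1$. A compact convex set $K$ is {\it $\gamma$-sharp} at $a\in K$ if, for some $c_0>0$,
$$z(v-a)\le -c_0\max\{s(v-a),0\}^{\gamma}\qquad\text{for all }v\in K.$$
The condition is one-sided, so $a$ may be an end of an edge. A disk is $2$-sharp at its boundary points. Let $T(\eps)$ be the least $T$ such that the rectangle
$$|s(v-a)|\le\eps,\qquad |z(v-a)|\le\eps^\gamma$$
contains three non-collinear points $p/q$, with $p\in\Z^2$ and $1\le q\le T$.

\begin{theorem}\label{main}
Suppose that $\rho(\wf)$ has interior and is $\gamma$-sharp at $a$. There is $C>0$ such that, for every invariant $\mu$ with $\rho(\mu)=a$, every $x\in\mathrm{supp}(\mu)$, every $n\ge1$ and every $\eps\in(0,1)$,
$$s(D_n(x))\le C\Big(n\eps+\int_\eps^1T(u)\,du\Big).$$
If $\int_0^1T(u)\,du<\infty$, then $\|D_n(x)\|$ is bounded uniformly in $n$, $x$ and $\mu$.
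\end{theorem}

Typically $T(\eps)=\eps^{-(1+\gamma)/3+o(1)}$, which gives the following.

\begin{corollary}\label{typical}
Fix $\gamma>1$ and $\delta>0$. For almost every choice of $a$ and $(s,z)$, the following holds for all $f$, $\mu$ and $x$ as in theorem \ref{main}.
\begin{enumerate}
\item If $\gamma<2$, then $D_n(x)$ is bounded, and every minimal subset of $\mathrm{supp}(\mu)$ is semi-conjugate to the translation by $a$.
\item If $\gamma\ge2$, then $s(D_n(x))\le Cn^{\frac{\gamma-2}{\gamma+1}+\delta}$.
\end{enumerate}
When $\gamma\le2$, this holds for every $(s,z)$ and almost every $a$.
\end{corollary}

The bounds of \cite{AZ,LT} give only $Cn^{1-1/\gamma}$. For instance, where the boundary has positive curvature, they give $\sqrt n$ and we obtain $n^\delta$.

Next we turn these estimates into a restriction on the shape of rotation sets.

\begin{theorem}\label{obstruction}
Suppose that $\rho(\wf)$ has interior and has an edge $[a,b]$ whose line contains no rational point. Then no orbit has bounded deviation from $a$. So if $\rho(\wf)$ is $\gamma$-sharp at $a$, then $\int_0^1T(u)\,du=\infty$.

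In particular, let $K$ be a compact convex set with interior which is $\gamma$-sharp at an end of an edge, for some $\gamma<2$. Then for almost every $v\in\R^2$, the set $K+v$ is not a rotation set.
\end{theorem}

An example is the sum of the ball $\{|s|^p+|z|^p\le1\}$, $1<p<2$, with a segment parallel to the $s$-axis. Its boundary is of class $C^1$.

Our last result shows that the flatness of the boundary really decides these questions. If $z(a)=z(b)$, put
$$K_\gamma(a,b)=\big\{v:\ z(v-a)\le-\mathrm{dist}\big(s(v),s([a,b])\big)^\gamma\big\}.$$

\begin{theorem}\label{examples}
\begin{enumerate}
\item Let $\gamma>2$. For almost every $a$ and $(s,z)$ there is $f$ such that $\rho(\wf)$ has interior, $a\in\rho(\wf)\subset K_\gamma(a,a)$, and no orbit has bounded deviation from $a$.
\item Let $\gamma>5$. For almost every pair $(a,b)$ there is $f$ such that $\rho(\wf)$ has interior and $[a,b]\subset\rho(\wf)\subset K_\gamma(a,b)$.
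\end{enumerate}
\end{theorem}

{\bf Remarks:}
\begin{itemize}
\item By part 1, the exponent $2$ in corollary \ref{typical} is optimal.
\item Take a typical segment $[a,b]$ and ask for a rotation set with interior lying between $[a,b]$ and $K_\gamma(a,b)$. There is none if $\gamma<2$, and there is one if $\gamma>5$. We do not know the critical exponent, which lies in $[2,5]$.
\item Theorem \ref{examples} prescribes an edge and a bound for the rotation set, not the whole set. We do not obtain a characterization of rotation sets.
\end{itemize}

Section 2 recalls the result we start from and explains the method. Section 3 contains the auxiliary lemmas, followed by the proofs of the statements above.

\section{A known result and some ideas on the proofs}

We use the theorem of Addas-Zanata \cite{AZ} in the form proved by Le Calvez and Tal \cite{LT}.

\begin{theorem}\label{known}
If $\rho(\wf)$ has interior, then the distance from $\wf^n(p)-p$ to $n\rho(\wf)$ is bounded uniformly in $p\in\R^2$ and $n\ge1$.
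\end{theorem}

This gives each supporting line a height function which never increases along orbits. It is a sub-action in the sense of Ma\~n\'e \cite{Ma}, with the holes of its sublevel sets filled in. Orbits of constant height play the role of the minimizing orbits of Aubry--Mather theory \cite{Ba}.

Let $\alpha$ be such an orbit with rotation vector $a$. Let $\beta$ be one for the supporting line which crosses the tangent at distance $\eps$ from $a$. Each integer translate of $\beta$, in space and time, overtakes $\alpha$ and passes either above or below it. These outcomes are ordered, so the translates form a ruler that measures the tangential position of $\alpha$. On this ruler $\alpha$ cannot advance faster than $\eps$. We show that the rulers for $\eps$ and $\eps/2$ agree up to an error of order $\eps T(\eps)$, and we add up the errors.

An estimate based on distances in the plane would lose a constant at every scale, and the sum would diverge. So we compare consecutive rulers through exact relations between braids on three strands. Distances are used only at the first scale.

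For theorem \ref{obstruction}, suppose $\alpha$ has bounded deviation. Then one of its translates passes between two very close copies of an orbit with rotation vector $b$, which is impossible.

The examples are limits of flows on $\T^3$. Successive approximation goes back to Anosov and Katok \cite{AK}, and was used by Avila to realize a segment without rational points (see the account in \cite{Ko}). Triples of cross sections appear in Kwapisz \cite{Kw3}.

\section{Proofs}

\subsection{Auxiliary results}

Until the end of subsection 3.4, $K=\rho(\wf)$ has interior, $a\in K$, and $z(v-a)\le0$ on $K$. We orient the plane by $(s,z)$ and call $z$ vertical. Choose an isotopy $f_t$, $t\in\R$, with $f_0=\mathrm{id}$ and $f_{t+1}=f_t\circ f$. For $p\in\R^2$ put $p(t)=\wf_t(p)-ta$. Rotation vectors are measured from $a$, so $0\in K\subset\{z\le0\}$. We write $\rho_p$ for the limit of $p(t)/t$ as $t\to\pm\infty$, when it exists.

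The lattice
$$\Lambda=\{(v-na,n):\ v\in\Z^2,\ n\in\Z\}\subset\R^3$$
has coordinates $(s,z,t)$. It acts on the plane by $\lambda p=\wf^{-n}(p)+v$. This translates the curve $\{(p(t),t)\}$ by $\lambda$.

A {\it supporting covector} is a form $\xi=z+\kappa(s-\eps t)$, $\kappa\ge0$, with $\max_{v\in K}\xi(v,1)=0$. By theorem \ref{known} there is $M$ such that $\xi(p(t'),t')\le\xi(p(t),t)+M$ whenever $t\le t'$.

\begin{lemma}\label{height}
For each supporting covector $\xi$ there is a function $U_t(p)$ such that:
\begin{enumerate}
\item $\xi(p(t),t)-M\le U_t(p)\le\xi(p(t),t)$;
\item $U_t(p)$ is continuous and non-increasing in $t$, and $U_{t+t(\lambda)}(\lambda p)=U_t(p)+\xi(\lambda)$;
\item each set $\{U_t<h\}$ is an open topological disk;
\item if $\xi(\rho(\mu),1)=0$, then $U_t(p)$ is constant in $t$ for $\mu$-almost every $p$.
\end{enumerate}
\end{lemma}

\pf Let $O_{t,h}$ be the set of $p$ such that $\xi(p(t'),t')<h$ for some $t'\le t$. It is a union of pairwise intersecting open topological half-planes, so it is connected. Let $A_{t,h}$ be the union of the closed disks bounded by Jordan curves in $O_{t,h}$. This is an open disk. It increases with $t$ and $h$, and it equals $\bigcup_{h'<h}A_{t,h'}$. Define $U$ by $\{U_t<h\}=A_{t,h}$.

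At time $t$, the set $A_{t,h}$ lies between the half-planes $\xi<h$ and $\xi<h+M$, which gives 1. For $\eta>0$ and small $t'-t>0$ we have $O_{t',h}\subset O_{t,h+\eta}$, which gives continuity. Equivariance is clear. Finally, $U_1-U_0\le0$ differs from $\xi(p(1)-p,1)$ by a bounded measurable coboundary on $\T^2$. So its integral is $\xi(\rho(\mu),1)$, and 4 follows. $\Box$

\medskip
We call $U$ the {\it height function} of $\xi$, and sometimes write $\xi_U$ for $\xi$. A point $p$ is {\it $U$-extremal} if $\rho_p$ exists and $U_t(p)$ is a constant, denoted $U(p)$.

\medskip
{\bf Arcs.} Fix three points of the plane. An {\it arc} is an isotopy class of simple arcs which join two of them and avoid the third. Two arcs with different pairs of ends are {\it adjacent} if they have representatives with disjoint interiors. Arcs and adjacency form the Farey graph (see \cite{FM}).

For an oriented arc $e$, let $\w(e)$ be the change along $e$ of the argument as seen from the third point. It is computed after applying $p\mapsto p(t)$, and it is continuous in $t$. For three arcs forming a closed path, let $\Sigma$ be the sum of the three numbers $\w$. It is an odd multiple of $\pi$, hence independent of $t$. For a straight triangle it is $\pm\pi$. We use two facts.
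\begin{itemize}
\item[(F1)] An arc adjacent to a given arc $e$ is determined by its ends and by $\w$. If $e'$ and $e''$ are adjacent to $e$ and $\Sigma(e,e',e'')=\pm\pi$, then $e'$ and $e''$ are adjacent.
\item[(F2)] If $e_1\ne e_2$ have the same ends, then two arcs which have the same ends and are adjacent to both $e_1$ and $e_2$ are equal.
\end{itemize}
For (F1), the neighbours of $e$ form a sequence $(e_j)_{j\in\Z}$ under the half twist about $e$. Consecutive terms are adjacent, and $\Sigma(e,e_i,e_j)=\pm(j-i)\pi$ for odd $j-i$. Fact (F2) holds because every $4$-cycle in the Farey graph has a diagonal.

A height function selects arcs and arguments. If $U_t(p)<h$, a {\it tail} of $p$ is a proper simple ray from $p$ in $\{U_t<h\}$ which stays at bounded distance from a downward vertical half-line. By item 3 of lemma \ref{height}, the following objects do not depend on the choices made.
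\begin{itemize}
\item If $U_t(p)<h<U_t(q)$, slide $p$ down a tail. The branch of $\arg(q(t)-p(t))$ which tends to $\pi/2$ in this motion is denoted $\theta_{pq}$, or $\theta^U_{pq}$.
\item If $U_t(p),U_t(q)<h<U_t(r)$, then $[p,q]$ is the arc contained in $\{U_t<h\}$.
\item If $U_t(r)<h<U_t(p),U_t(q)$, then $[p,q]$ is the arc which avoids a tail of $r$.
\end{itemize}
They have the following properties.
\begin{itemize}
\item[(P1)] While the defining inequalities persist, the arcs do not change and the branches are continuous in $t$, because the disks are nested. We extend each branch to all $t$ by continuity.
\item[(P2)] $\w([p,q])=\theta_{qr}-\theta_{pr}$ if $r$ is highest, and $\w([p,q])=\theta_{rq}-\theta_{rp}$ if $r$ is lowest. In the first case the arc and the tails of $p,q$ lie in a disk missing $r$. In the second, sliding $r$ defines a continuous argument off its tail.
\item[(P3)] If $U_t(p)<U_t(q)<U_t(r)$, then $[p,q]$ and $[q,r]$ are adjacent. Indeed, draw $[p,q]$ off a tail of $p$, and then $[q,r]$ off their union.
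\item[(P4)] If the defining inequalities hold with a gap greater than $M$, then the arc is a straight segment and the branch is {\it principal}, meaning that it lies in $(-\pi/2,3\pi/2)$. This follows from item 1 of lemma \ref{height}.
\end{itemize}

Let $r$ be $U$-extremal and suppose $\xi_U(\rho_p,1)<0$. Then $U_t(p)$ decreases from $+\infty$ to $-\infty$. Let $\Theta(r,p)=\Theta(p,r)$ be the total change of $\arg(p(t)-r(t))$, an odd multiple of $\pi$. Write $\vartheta_p$ for the branch $\theta_{rp}$ of early times. It tends to the principal argument of $\rho_r-\rho_p$ as $t\to-\infty$. The branch $\theta_{pr}$ of late times has the same limit as $t\to+\infty$, so
$$\theta_{pr}=\vartheta_p-\Theta(r,p).$$
For three points, $e^-_{pq}$ and $e^+_{pq}$ denote the classes of the straight segment from $p(t)$ to $q(t)$ for $t$ near $-\infty$ and $+\infty$.

\begin{lemma}\label{cross}
Let $r$ be $U$-extremal, with $\xi_U(\rho_p,1)<0$ and $\xi_U(\rho_q,1)<0$. Suppose that $U_t(p)<U(r)<U_t(q)$ at some time, and put $m=[r,p]$, $m'=[q,r]$ at that time. Then consecutive terms of $e^-_{pq},m,m',e^+_{pq}$ are adjacent, and
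$$\Sigma(m,e^-_{pq},m')=-\Theta(r,p),\qquad\Sigma(m,e^+_{pq},m')=-\Theta(r,q).$$
If both angles $\Theta$ belong to $\{\pm\pi\}$, then $m$ and $m'$ are adjacent to both $e^\pm_{pq}$, and $e^-_{pq}=e^+_{pq}$ if and only if the two angles are equal.
\end{lemma}

\pf Just before $p$ reaches the height of $r$, the order of heights is $r<p<q$. Just after $q$ leaves that height, it is $p<q<r$. So (P1), (P3) and (P4) give the adjacencies. With $\psi=\theta_{pq}$, (P2) gives
\begin{equation}\label{wind}
\begin{aligned}
\w(m)&=\psi-\vartheta_q,&\quad \w(m')&=\vartheta_p-\Theta(r,p)-\psi,\\
\w(e^-_{pq})&=\vartheta_q-\vartheta_p,&\quad \w(e^+_{pq})&=\vartheta_q-\vartheta_p-\Theta(r,q)+\Theta(r,p).
\end{aligned}
\end{equation}
Adding gives the two sums, and (F1) gives the rest. $\Box$

\medskip
Let $p$ be $U$-extremal and $q$ be $V$-extremal, where $\xi_V$ has the larger $\kappa$. We call $(p,q)$ {\it transverse} if $\xi_U(\rho_q,1)<0$ and $\xi_V(\rho_p,1)<0$. Then $\arg(\rho_p-\rho_q)\in(\pi/2,\pi)$, so $q$ overtakes $p$ from left to right. We say that $q$ {\it passes above} $p$ if $\Theta(p,q)=-\pi$, and {\it passes below} $p$ if $\Theta(p,q)=\pi$. Other values of $\Theta$ may occur. There is a simple criterion.
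\begin{itemize}
\item[($*$)] If at some time $U_t(q)-U(p)$ and $V(q)-V_t(p)$ both exceed $M$, then $q$ passes above $p$. If both are less than $-M$, then $q$ passes below $p$.
\end{itemize}
Indeed, one inequality persists in the past and the other in the future. So $q(t)-p(t)$ never points straight down in the first case, and never straight up in the second.

\begin{lemma}\label{order}
Let $(p,q)$ be transverse, and let $\lambda\in\Lambda$ satisfy $\xi_U(\lambda)>0$, $\xi_V(\lambda)>0$ and $t(\lambda)\ge0$. Then $q$ passes below $p$, or $\lambda q$ passes above $p$.
\end{lemma}

\pf Put $q'=\lambda q$, $\Theta=\Theta(p,q)$, $\Theta'=\Theta(p,q')$ and $e^\pm=e^\pm_{qq'}$. At all times $U_t(q')\ge U_t(q)+\xi_U(\lambda)$ and $V(q')>V(q)$. So $\tau=\theta^V_{qq'}-\theta^U_{qq'}$ is a constant. It does not change when $q$ is replaced by a translate.

Lemma \ref{cross}, applied to $U$, gives a chain of adjacent arcs $e^-,m,m',e^+$, where $m$ goes from $p$ to $q$ and $m'$ from $q'$ to $p$. For $V$, the point $p$ descends past $q'$ and then past $q$. This gives a chain $e^-,l',l,e^+$, where $l$ and $l'$ have the same ends as $m$ and $m'$. Comparing limits at infinity, $\theta^V_{qp}=\vartheta_q-\pi$ and $\theta^V_{pq'}=\vartheta_{q'}-\Theta'-\pi$. So (P2) and (\ref{wind}) give
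\begin{equation}\label{compare}
\w(l)=\w(m)+\Theta'+\pi+\tau,\qquad \w(l')=\w(m')+\Theta-\pi-\tau.
\end{equation}
Together with lemma \ref{cross}, this yields
$$\Sigma(l,e^+,l')=\Theta,\qquad \Sigma(m,e^-,l')=-\pi-\tau,\qquad \Sigma(l,e^+,m')=\pi+\tau.$$

We first show that $\tau=0$. By ($*$), $\lambda^jq$ passes below $p$ for $j$ near $-\infty$ and above $p$ for $j$ near $+\infty$. So, to compute $\tau$, we may assume $\Theta=\pi\ne\Theta'$. Then $e^-\ne e^+$ by lemma \ref{cross}. By (F1), both $m'$ and $l'$ are adjacent to both $e^\pm$. So $m'=l'$ by (F2), and (\ref{compare}) gives $\tau=0$.

Now return to the given $q$. As $\tau=0$, (F1) shows that $m$ is adjacent to $l'$ and $l$ to $m'$. Hence $m'$ and $l'$ are adjacent to both $m$ and $l$. By (F2), $m=l$ or $m'=l'$. By (\ref{compare}), $\Theta'=-\pi$ or $\Theta=\pi$. $\Box$

\medskip
The next lemma compares two rulers. Let $U,V,W$ be height functions with increasing values of $\kappa$, and with $\xi_U=z$.

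\begin{lemma}\label{four}
Let $\alpha,\alpha'$ be $U$-extremal with rotation vector $0$, let $d$ be $V$-extremal, and let $c$ be $W$-extremal. Assume that $(\alpha,d)$, $(\alpha,c)$ and $(d,c)$ are transverse, and that:
\begin{itemize}
\item[(i)] $c$ passes below $\alpha$ and above $\alpha'$, while $d$ passes above $\alpha$ and below $\alpha'$;
\item[(ii)] neither $\alpha$ nor $\alpha'$ has $V$-height $V(d)$ at the same time as $c$, or has $W$-height $W(c)$ at the same time as $d$.
\end{itemize}
If $U_t(d)<U(\alpha),U(\alpha')<U_t(c)$ at some time, then $c$ does not pass above $d$. If $U_t(c)<U(\alpha),U(\alpha')<U_t(d)$ at some time, then $c$ does not pass below $d$.
\end{lemma}

\pf Let $\omega_c,\omega_d,\omega\in(\pi/2,\pi)$ be the arguments of $-\rho_c$, $-\rho_d$ and $\rho_d-\rho_c$. The chord from $\rho_d$ to $\rho_c$ is steeper than the supporting line of $\xi_V$, and the chord from $0$ to $\rho_d$ is flatter. So $\omega<\omega_d$. Below, brackets and branches refer to $U$ at the time given in the hypothesis.

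Consider the first assertion, and suppose $\Theta(d,c)=-\pi$. Work with the three points $\alpha,c,d$. We have $\Theta(d,\alpha)=\Theta(d,c)$, and by (ii) lemma \ref{cross} applies to $V$ with $r=d$. So $e^-_{\alpha c}=e^+_{\alpha c}$. This arc is adjacent to both $e^\pm_{dc}$, since at either end of time the three points form a nondegenerate triangle. Lemma \ref{cross}, applied to $U$ with $r=\alpha$, shows that $e^-_{dc}\ne e^+_{dc}$ and that $[\alpha,c]$ is adjacent to both. By (F2), $[\alpha,c]=e^-_{\alpha c}$.

Now work with $\alpha',c,d$, where $\Theta(c,\alpha')=\Theta(c,d)$. The same argument, with $W$ in place of $V$, gives $[\alpha',d]=e^-_{\alpha'd}$.

A straight segment has $|\w|<\pi$. As $t\to-\infty$, the branch $\theta_{dc}$ tends to $\omega+2\pi j$ for some integer $j$. Then
$$\w([\alpha',d])=\theta_{dc}-\theta_{\alpha'c}\to\omega+2\pi j-\omega_c,$$
so $j=0$. But then
$$\w([\alpha,c])=\theta_{dc}-\theta_{d\alpha}\to\omega-(\omega_d+\pi)<-\pi,$$
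a contradiction.

For the second assertion, suppose $\Theta(d,c)=\pi$. In the same way, $V$ gives $[\alpha',c]=e^+_{\alpha'c}$ and $W$ gives $[\alpha,d]=e^+_{\alpha d}$. Let $t\to+\infty$, so that $\theta_{cd}\to\omega+2\pi j$. From $\w([\alpha,d])=\theta_{cd}-\theta_{c\alpha}\to\omega+2\pi j-\omega_c$ we get $j=0$. Then $\w([\alpha',c])=\theta_{cd}-\theta_{\alpha'd}\to\omega-(\omega_d+\pi)$, again a contradiction. $\Box$

\subsection{Proof of theorem \ref{main}}

Let $U$ be the height function of $z$. Since $a$ is an extremal point of $K$, almost every point for $\mu$ lifts to a $U$-extremal point $\alpha$ with $\rho_\alpha=0$. By continuity of $D_n$, it is enough to bound $s(\alpha(n)-\alpha(0))$ for such points, with a constant independent of $\alpha$. If $K\subset\{s\le0\}$, theorem \ref{known} does this. So assume otherwise.

\medskip
{\bf Scales.} Fix a small $\eps_0>0$ and put $\eps_k=2^{-k}\eps_0$. Let
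$$\kappa_k=\min\{-z/(s-\eps_k):\ (s,z)\in K,\ s>\eps_k\}.$$
Then $\xi_k=z+\kappa_k(s-\eps_kt)$ is a supporting covector; let $U^k$ be its height function. The $\kappa_k$ decrease strictly, and $\kappa_k\ge c_0\eps_k^{\gamma-1}$. As $K$ has at most countably many edges, we may choose $\eps_0$ so that each of these supporting lines meets $K$ in a single point $\rho_k$. Its depth $r_k=-z(\rho_k)$ is at least $c_0\eps_k^\gamma$.

Choose a $U^k$-extremal point $\beta_k$, typical for an ergodic measure with rotation vector $\rho_k$. Use the same point throughout each maximal block of indices with the same $\rho_k$. The pair $(\alpha,\beta_k)$ is transverse, and so is $(\beta_{k+1},\beta_k)$ if $\rho_{k+1}\ne\rho_k$.

Fix $m\ge0$. For $0\le k\le m$ put
$$T_k=T(\eps_k),\qquad \eta_k=\eps_k^\gamma T_k,\qquad H_k=100\sum_{j=k}^m\eta_j,\qquad S_k=H_k/\eps_k^\gamma.$$
Then $S_k\ge T_k$. Since $\gamma>1$,
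\begin{equation}\label{sum}
\sum_{k\le m}\eps_kS_k\le C\sum_{k\le m}\eps_kT_k\le2C\int_{\eps_m/2}^1T(u)\,du.
\end{equation}
By the definition of $T$, the lattice $\Lambda$ has three independent vectors in the box $|s|\le\eps_kT_k$, $|z|\le\eta_k$, $|t|\le T_k$. So any point of $\R^3$ can be approximated in any coset of $\Lambda$ with errors at most
\begin{equation}\label{error}
(2\eps_kT_k,\ 2\eta_k,\ 2T_k).
\end{equation}

\medskip
{\bf Probes.} Let $\beta$ be the point used for a block $k_1\le k\le k_2$ in $[0,m]$, and let $r$ be its depth. Let $\tau(u)$ be the first time at which $U_t(\beta)=u$. This function decreases and is asymptotic to $-u/r$. So the mean of $\tau(u-2H)-\tau(u+2H)$ over $[-L,L]$ tends to $4H/r$ as $L\to\infty$.

Put $H_{-1}=2H_0+M$. By Markov's inequality there is $u$ such that, for both $H=H_{k_1-1}$ and $H=H_{k_2}$,
\begin{equation}\label{window}
\begin{aligned}
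U_t(\beta)&>u+H&&\text{for }t\le\tau(u)-10H/r,\\
U_t(\beta)&<u-H&&\text{for }t\ge\tau(u)+10H/r.
\end{aligned}
\end{equation}
A {\it $k$-probe} is a translate $\lambda\beta_k$. We identify it with its {\it position}
$$P=\lambda+(s^*,\,u-U(\alpha),\,\tau(u))\in\R^3.$$
The constant $s^*$ is arbitrary, except in the first block, where we choose it so that $\xi_0(P)=U^0(\lambda\beta_0)-U(\alpha)$.

Lemma \ref{order} has the following consequence. Let $P,P'$ be $k$-probes, and suppose that $P'-P$ satisfies $z>0$, $t\ge0$ and $s\ge\eps_kt$. Then $P$ passes below $\alpha$, or $P'$ passes above $\alpha$. The same holds for any translate of $\alpha$.

A {\it $k$-witness} is a pair of $k$-probes $(P_1,P_2)$ such that $P_1$ passes above $\alpha$, $P_2$ passes below $\alpha$, and
$$z(P_1)\le0,\qquad z(P_2)\ge H_k,\qquad 0\le t(P_2-P_1)\le n.$$
Its {\it gain} is $s(P_2-P_1)$ and its {\it duration} is $t(P_2-P_1)$. By the preceding paragraph,
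\begin{equation}\label{speed}
\text{gain}<\eps_k\cdot\text{duration}.
\end{equation}

\medskip
{\bf The first scale.} Take $P_1$ with $z\in[-4\eta_0,0]$ and $(s,t)$ near $(s(\alpha(0))+C_2S_0,\ C_1S_0)$. Take $P_2$ with $z\in[H_0,H_0+4\eta_0]$ and $(s,t)$ near $(s(\alpha(n))-C_2S_0,\ n-C_1S_0)$. Here ``near'' refers to (\ref{error}).

If $C_1$ is large, then (\ref{window}) gives $U_0(P_1)-U(\alpha)>M$ and $U_n(P_2)-U(\alpha)<-M$. By lemma \ref{height},
$$U^0_t(\alpha)-U(\alpha)=\kappa_0\big(s(\alpha(t))-\eps_0t\big)+O(M).$$
So if $C_2$ is large compared with $C_1$, then ($*$) shows that $P_1$ passes above $\alpha$ and $P_2$ below it. The constants do not depend on $\alpha$, $n$ or $m$. Hence either $n\le CS_0$, or there is a $0$-witness with gain at least $s(\alpha(n)-\alpha(0))-CS_0$.

\medskip
{\bf From one scale to the next.} We prove the following, with $C$ depending only on $c_0$ and $\gamma$.

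\medskip
{\it If $k<m$ and there is a $k$-witness with gain $G$, then either $G\le C\eps_kS_k$, or there is a $(k+1)$-witness with gain at least $G-C\eps_kS_k$.}

\medskip
If $\rho_{k+1}=\rho_k$, the same witness serves. So assume $\rho_{k+1}\ne\rho_k$. Write $\eps,\eta,S$ for $\eps_k,\eta_k,S_k$, and $V=U^{k+1}$, $W=U^k$, $H=H_{k+1}$. Thus $H_k=H+100\eta$. Choose large constants $1\ll L_1\ll L_2\ll L_3$. By (\ref{speed}) we may assume that the duration is at least $5L_3S$.

All positions below are prescribed up to the errors (\ref{error}). In the $(s,t)$-plane put $B=(2\eps S,S)$, and let $O$ be such that $P_2$ lies over $O+L_3B$. Choose $\lambda\in\Lambda$ with $z(\lambda)$ near $H+50\eta$, such that $P_1+\lambda$ lies over $O-L_3B$. Put $\alpha'=\lambda\alpha$. For $x\in\R$ put $O_x=O+(x,0)$, and choose $(k+1)$-probes $Q_1(x)$, $Q_2(x)$ such that
\begin{align*}
Q_2(x)&\text{ lies over }O_x-L_3B,\text{ with $z$ near }H+2\eta,\\
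Q_1(x)+\lambda&\text{ lies over }O_x+L_3B,\text{ with $z$ near }H+45\eta.
\end{align*}
Then $z(Q_2(x))\ge H$ and $z(Q_1(x))\le0$.

\medskip
{\it Claim: for every $x$, $Q_2(x)$ passes below $\alpha$ or $Q_1(x)$ passes above $\alpha$.}

Suppose not. For $j=0,\dots,4$ choose $(k+1)$-probes $d_j$ and $k$-probes $c_j^\pm$ as follows:
\begin{align*}
d_j&\text{ lies over }O_x+jL_1S\,(2\eps,1),&&\text{with $z$ near }H+20\eta,\\
c_j^\pm&\text{ lies over }O+jL_1S\,(\tfrac{11}4\eps,2)\pm L_2B,&&\text{with $z$ near }H+75\eta.
\end{align*}
Compare $d_j$ with $Q_2(x)$ and $Q_1(x)+\lambda$, and compare $c_j^\pm$ with $P_2$ and $P_1+\lambda$. As $L_3$ is large, lemma \ref{order} shows that hypothesis (i) of lemma \ref{four} holds for each pair $(d_j,c_j^\pm)$.

To obtain (ii), note that
$$\xi_k/\kappa_k=s-\eps t+z/\kappa_k,\qquad \xi_{k+1}/\kappa_{k+1}=s-\eps t/2+z/\kappa_{k+1},$$
and that $z=O(\eta)$ contributes only $O(\eps S)$ to these expressions. Fix a sign, and let $\lambda_d,\lambda_c$ be the translations taking $d_j,c_j^\pm$ to $d_{j+1},c_{j+1}^\pm$. As $L_1$ is large, both have $t>0$, and
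$$\xi_{k+1}(\lambda_d)>0,\qquad \xi_k(\lambda_c)>0,\qquad \xi_{k+1}(\lambda_c-\lambda_d)>0>\xi_k(\lambda_c-\lambda_d).$$
Now let $j$ increase. The interval of times at which $\alpha$ (or $\alpha'$) has $V$-height $V(d_j)$ moves strictly earlier, and the interval at which $c_j^\pm$ has that height moves strictly later. Likewise, the interval at which $\alpha$ (or $\alpha'$) has $W$-height $W(c_j^\pm)$ moves strictly earlier, and that of $d_j$ moves strictly later. So each of the four conditions in (ii) fails for at most one $j$. Thus (ii) holds for some pair $(d_j,c_j^+)$ and for some pair $(d_i,c_i^-)$.

By (\ref{window}), each of these probes crosses both heights $U(\alpha)$ and $U(\alpha')$ within time $O(S)$ of its $t$-coordinate. As $L_2$ is large, $d_j$ crosses both before $c_j^+$ reaches either, and $c_i^-$ crosses both before $d_i$ reaches either. By lemma \ref{four}, $c_j^+$ does not pass above $d_j$, and $c_i^-$ does not pass below $d_i$.

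Translate the first pair so that $d_j$ becomes $d_i$. The translation from $c_i^-$ to the image of $c_j^+$ is $2L_2B$ in the $(s,t)$-plane, up to errors $O(L_1\eps S)$ and $O(L_1S)$, and it has $z=O(\eta)$. So $\xi_k$, $\xi_{k+1}$ and $t$ are positive on it. This contradicts lemma \ref{order} and proves the claim.

\medskip
By ($*$), $Q_2(x)$ passes below $\alpha$ for $x$ near $-\infty$ and above $\alpha$ for $x$ near $+\infty$. So for some $x$, the probe $Q_2(x)$ passes below $\alpha$ and $Q_2(x+\eps S)$ does not. By the claim, $Q_1(x+\eps S)$ passes above $\alpha$. The pair $(Q_1(x+\eps S),Q_2(x))$ is a $(k+1)$-witness: its duration is the old one less $4L_3S+O(S)$. Its gain is $G-O(L_3\eps S)$, as required.

\medskip
{\bf Conclusion.} Iterating, and using (\ref{speed}) at scale $m$, we get
$$s(\alpha(n)-\alpha(0))\le C\sum_{k\le m}\eps_kS_k+n\eps_m.$$
For $\eps\le\eps_0/2$, choose $m$ with $\eps\le\eps_m/2<2\eps$ and apply (\ref{sum}). For larger $\eps$ the estimate is trivial.

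Now suppose $\int_0^1T<\infty$. Let $\phi$ be $s(D_1)$ or $z(D_1)$. Its Birkhoff sums are bounded above on $\mathrm{supp}(\mu)$, by what we proved or by theorem \ref{known}. Let $g\ge0$ be their supremum over $n\ge0$. Then $\phi+g\circ f-g\le0$ has zero integral, so it vanishes almost everywhere. Hence the Birkhoff sums are bounded in absolute value by $\sup g$, almost everywhere and so on all of $\mathrm{supp}(\mu)$. $\Box$

\subsection{Proof of corollary \ref{typical}}

Put $\|(s,z,t)\|_\eps=\max\{|s|/\eps,\ |z|/\eps^\gamma,\ |t|\}$.

\begin{lemma}\label{arith}
For almost every $a$ and $(s,z)$, and for every $(s,z)$ and almost every $a$ if $\gamma\le2$, the following holds whenever $\sigma<(1+\gamma)/3<\sigma'$. For small $\eps$ we have $T(\eps)\le\eps^{-\sigma'}$. Also, every real covector is within $o(\eps^\sigma)$ of the dual lattice of $\Lambda$, in the norm dual to $\|\cdot\|_\eps$.
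\end{lemma}

\pf Put $N=\eps^{-\sigma}$. We first show that for small $\eps$ no nonzero $\lambda\in\Lambda$ has $\|\lambda\|_\eps\le N$. It suffices to treat dyadic $\eps$ and countably many $\sigma$.

The set of $a\in\T^2$ for which there is such a vector with $t\ne0$ has measure at most $4\eps^{1+\gamma}N^3$. Vectors with $t=0$ belong to $\Z^2$. If $\gamma\le2$, there is none for small $\eps$. If $\gamma>2$, such a vector $v$ has $|v|=O(\eps N)$, and it confines the direction of $z$ to a set of measure $O(\eps^\gamma N/|v|)$. The total is $O(\eps^{1+\gamma}N^2)$. These bounds are summable over dyadic $\eps$, so the Borel--Cantelli lemma applies.

Thus the first minimum of $\Lambda$ is at least $\eps^{-\sigma}$, for every $\sigma<(1+\gamma)/3$. The assertion on the dual lattice is then the transference theorem \cite{Ca}. By Minkowski's second theorem \cite{Ca}, the third minimum, and hence the covering radius $R$, is $O(\eps^{2\sigma-1-\gamma})$. Approximating the vectors $20R(\pm\eps/2,\pm\eps^\gamma/2,1)$ in $\Lambda$ gives $T(\eps)=O(R)$. $\Box$

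\medskip
If $\gamma<2$, take $\sigma'<1$. Then $T$ is integrable and theorem \ref{main} gives bounded deviations. On a minimal set, the Gottschalk--Hedlund theorem gives a continuous $g$ with $D_1=g-g\circ f$. The map $x\mapsto x+g(x)$ is the semi-conjugacy; it is onto when the translation by $a$ is minimal. If $\gamma\ge2$, take $\eps=n^{-1/\sigma'}$ in theorem \ref{main}. This gives the bound $Cn^{1-1/\sigma'}$. $\Box$

\subsection{Proof of theorem \ref{obstruction}}

Choose $z$ normal to the edge, and let $U$ be its height function.

\begin{lemma}\label{far}
There is $R$ with the following property. If $p,q$ are $U$-extremal, $0<U(q)-U(p)\le M+1$ and $|s(q(t)-p(t))|\ge R$, then $\theta_{pq}(t)$ is principal.
\end{lemma}

\pf As $K$ has interior, there are orbit segments along which $U$ drops by as much as we like. Fix one with a large drop, and translate it by $\Lambda$ so that it begins within one unit of the time $t$. We may arrange that its point $o$ starts more than $M$ above $q$ and ends more than $M$ below $p$ in height, and starts horizontally about halfway between them. If $R$ is large, $o$ stays strictly between $p$ and $q$ horizontally throughout.

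Let $e^-$ and $e^+$ be the straight segments from $p$ to $q$ at the start and at the end. They are distinct, as they pass on opposite sides of $o$. The straight segments $\bar l$ from $o$ to $p$ and $\bar l'$ from $q$ to $o$ do not change class, and they are adjacent to both $e^\pm$.

The function $U$ gives a chain of adjacent arcs $e^-,l',l,e^+$, with
$$\w(l)=\theta_{pq}-\theta_{oq},\qquad \w(l')=\theta_{po}-\theta_{pq}.$$
By (P4), $\theta_{oq}$ and $\theta_{po}$ are principal at one end of the time interval. They remain so, because the vectors are never vertical. The same formulas hold for $\bar l,\bar l'$ with the principal branch in place of $\theta_{pq}$. So $\Sigma(l,e^-,l')=\Sigma(\bar l,e^-,\bar l')=\pm\pi$. By (F1), $l$ is adjacent to $e^-$. By (F2), $l=\bar l$. Hence $\theta_{pq}$ is principal. $\Box$

\medskip
Suppose some orbit has bounded deviation from $a$. Its $\omega$-limit set $Y$ carries an ergodic measure, so $Y$ contains the projection of a $U$-extremal point $\alpha$ with $\alpha(t)$ bounded. Let $\beta$ be a $U$-extremal point with recurrent projection, typical for an ergodic measure with rotation vector $b$. Its projection is not in $Y$.

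Since $a$ is not rational, the closure of $\Z^2+\Z a$ is either the plane or a family of equally spaced parallel lines with equations $k\cdot v\in\Z$. In the second case the lines are not horizontal, because the horizontal line through $a$ has no rational point. So there is $R_0$ such that, for every $s_0$, the translates of $\alpha$ which stay in the strip $|s-s_0|\le R_0$ have heights dense in $\R$.

Choose $n$ such that $|s(\beta(n)-\beta(0))|$ is much larger than $R+R_0+M$. On $[0,n]$ the point $\beta(t)$ stays at distance at least some $d\in(0,1)$ from the trajectories of all lifts of points of $Y$. By recurrence there is $\lambda$ with $t(\lambda)\ne0$ such that $\beta'=\lambda\beta$ stays closer than $d$ to $\beta$ on $[0,n]$. We have $z(\lambda)\ne0$, since otherwise the line of the edge would contain a rational point. So $0<|U(\beta')-U(\beta)|\le M+1$.

Choose a translate $\alpha'$ of $\alpha$ with height strictly between $U(\beta)$ and $U(\beta')$, and lying horizontally about halfway between $\beta(0)$ and $\beta(n)$. Apply lemma \ref{far} at times $0$ and $n$. It shows that over $[0,n]$ one of the arguments of $\beta-\alpha'$ and $\beta'-\alpha'$ changes by about $\pi$, and the other by about $-\pi$. But $|\beta'-\beta|<|\beta-\alpha'|$ on $[0,n]$, so these changes differ by less than $\pi$. This contradiction proves the first assertion.

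The second follows from theorem \ref{main}. For the last, almost every translate of the line of the edge has no rational point, and corollary \ref{typical} applies to almost every translate of its end. $\Box$

\subsection{Proof of theorem \ref{examples}}

Write $\mathcal K=K_\gamma(a,b)$, with $b=a$ in part 1 and $s(b)<s(a)$ in part 2. Assume that lemma \ref{arith} holds at $a$ and at $b$. We return to the standard coordinates and identify $v\in\R^2$ with $(v,1)\in\R^3$. The map $f$ will be a limit of time-one maps of smooth vector fields $X$ on $\T^3$ with $dt(X)=1$.

We describe a triangle by three integer covectors $(\xi_1,\xi_2,\xi_3)$. They are positive in its interior and vanish on its left side, its base and its right side. The vertex opposite to the base is the apex. Orient $\R^3$ so that $\xi_1\wedge\xi_2\wedge\xi_3>0$.

\medskip
{\bf The triangles.} Put $\bar s=s(v-a)/\eps$, $\bar z=z(v-a)/\eps^\gamma$ and $L=3^\gamma$, and fix a large constant $A$. We choose integer covectors $\ell_1,\ell_2,\ell_3$ which approximate the following ones as in lemma \ref{arith}.
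\begin{itemize}
\item In part 1, take $1<\sigma<(1+\gamma)/3$. For $\ell_1,\ell_3$ use $\eps^\sigma$ times fixed covectors defining the upper sides of the triangle with vertices $(\bar s,\bar z)=(\pm2,-L),(1,L)$. For $\ell_2$ use $A\eps^\sigma(\bar z+L)$.
\item In part 2, take $2<\sigma<(1+\gamma)/3$. For $\ell_3$ use $\eps^\sigma(L-L\bar s-\bar z)$. For $\ell_1$ use its mirror image, approximated at $b$. For $\ell_2$ use $A\eps^{\sigma-1}(\bar z+L)$.
\end{itemize}
Call $(\ell_1,\ell_2,\ell_3)$ the {\it outer} triangle and $(\ell_1,\ell_2-\ell_1-\ell_3,\ell_3)$ the {\it inner} triangle. They have the same apex $u$.

Over bounded values of $s$ in part 2, and of $\bar s$ in part 1, the outer base lies at $\bar z=-L+o(1)$ and the inner base at $\bar z=-L+O(1/A)$. The apex has $\bar z=O(1)$ in part 1 and $\bar z=O(1/\eps)$ in part 2. So for small $\eps$ the following hold.
\begin{itemize}
\item[(T1)] Both triangles contain $[a,b]$ in their interiors and have their base vertices in $\mathcal K$, strictly below the line $\bar z=0$.
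\item[(T2)] As $\eps\to0$, the triangles shrink to $[a,b]$, the base vertices tend to $b$ and $a$, the lines of all sides tend to $\bar z=0$, and $\ell_2(u)\to0$.
\item[(T3)] In part 1, $\ell_2(a)>2(\ell_1+\ell_3)(a)$, and $s(u-a)/\ell_2(u)\to\infty$.
\end{itemize}

\medskip
{\bf Stages.} A {\it stage} over a triangle $\Delta=(\xi_1,\xi_2,\xi_3)$ consists of:
\begin{itemize}
\item a vector field $X$ on $\T^3$ with $dt(X)=1$;
\item smooth maps $y_i:\T^3\to\R/\Z$ in the classes $\xi_i$;
\item a compact set $Q$, with a positively oriented smooth frame $e_1,e_2,e_3$ on it such that $dt(e_i)=1$.
\end{itemize}
Say that $y_i$ is {\it active} where $y_i\ne1/2$. For $(i,j,k)$ in cyclic order, let $N_i$ be the vector field dual to $dy_j\wedge dy_k$. We require:
\begin{itemize}
\item[(S1)] On $Q$, $X$ is a convex combination of the $e_i$. Also $dy_i(e_j)=0$ for $i\ne j$, and $dy_i(e_i)\ge0$, with strict inequality where $y_i$ is active.
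\item[(S2)] Outside a compact subset of $\mathrm{int}\,Q$, we have $dy_1(X),dy_3(X)\ge0\ge dy_2(X)$, and at most two of the $y_i$ are active. Where $y_j$ and $y_k$ are active there, $dy_i=0$ and $N_i$ is a positive multiple of $X$.
\end{itemize}
For stage $0$, let $\Delta$ be one of the inner triangles. Take $Q=\T^3$ and $y_i=\xi_i$, and let the $e_i$ be the vertices. Let $X$ be a convex combination of $e_1$ and $e_3$ depending only on $y_2$, and equal to each of them on some open set.

\medskip
{\bf The next stage.} Given a stage, we first choose a field $X^0$ which satisfies the inequalities in (S2) everywhere. At stage $0$ take $X^0=X$. At later stages, interpolate between $X$ and $e_1$ inside $Q$.

Define $\pi:\T^3\to\T^3$, homotopic to the identity, by $\xi_i\circ\pi=y_i$ on lifts. Let $\|\pi-\mathrm{id}\|$ be the sup norm for the lift. Call the tori $\xi_i=1/2$ {\it walls}, and their pairwise intersections {\it wall lines}. Over the complement of the walls, $\pi$ is a local diffeomorphism, and its domain there lies in $\mathrm{int}\,Q$.

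For a vector field $Y$ with values in the open cone over $\Delta$, put $\widehat Y=\sum\xi_i(Y\circ\pi)N_i$. Then $d\pi(\widehat Y)$ is a non-negative multiple of $Y$. Over the complement of the wall lines, $\widehat Y$ is nonzero. It lies in the cone of the $e_i$ on $Q$, and it is a positive multiple of $X$ outside $Q$. We write $Y^*=\widehat Y/dt(\widehat Y)$ there.

By (T1) and (T2) we can take $\eps$ so small that:
\begin{itemize}
\item the outer triangle lies in $\mathrm{int}\,\Delta$;
\item $\ell_1,-\ell_2,\ell_3$ are positive combinations of $\xi_1,-\xi_2,\xi_3$;
\item $\ell_2(u)\,(1+2\|\pi-\mathrm{id}\|)<1/8$.
\end{itemize}
The new stage will be over the inner triangle. Let $E_1,E_2,E_3$ be the basis dual to the $\ell_i$. Add generic constants to the $\ell_i$, regarded as circle-valued functions. Then the curves $\{\ell_1=\ell_3=0\}$ miss the wall lines, and the finite set $\mathcal V=\{\ell_1=\ell_2=\ell_3=0\}$ misses the walls.

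Let $\nu>0$ be small, and let $g$ be an orientation preserving circle diffeomorphism with $g(x)=\nu x$ for $|x|\le1/4$. Put
$$\varphi_1=\ell_1,\qquad \varphi_2=g(\ell_2)-\ell_1-\ell_3,\qquad \varphi_3=\ell_3,$$
$$F_1=E_2+g'(\ell_2)E_1,\qquad F_2=E_2,\qquad F_3=E_2+g'(\ell_2)E_3.$$
Then $d\varphi_i(F_j)=g'(\ell_2)\delta_{ij}$, and the $F_i$ lie in the cone over the outer triangle. The curves $\Gamma_i=\{\varphi_j=\varphi_k=0\}$ are tangent to $F_i$ and meet one another exactly in $\mathcal V$.

The tori $\ell_1=0$ and $\ell_3=0$ meet the wall lines in finite sets. So we can choose $g$ such that $\Gamma_1$ and $\Gamma_3$ also miss the wall lines. Take a cutoff function $\chi$ supported off the wall lines. We require $\chi=1$ near $\Gamma_1\cup\Gamma_3$, and on a neighbourhood of $\Gamma_2$ that does not depend on $\nu$.

Let $\mathcal B\subset\mathrm{int}\,\mathcal B'$ be unions of very small closed balls centred on $\mathcal V$. Let $Y=\sum\chi_iF_i$, for a partition of unity such that, outside $\mathrm{int}\,\mathcal B$, we have $\chi_i=1$ near $\Gamma_i$ and $\chi_2=0$ near $\{\varphi_2=0\}$. Finally let $\zeta$ be a smooth circle map of degree one, with $\zeta'>0$ on a very short interval around $0$ and $\zeta=1/2$ outside it. Define
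$$X'=(\chi\circ\pi)\,Y^*+(1-\chi\circ\pi)\,X^0,\qquad y_i'=\zeta\circ\varphi_i\circ\pi,$$
$$Q'=\pi^{-1}(\mathcal B'),\qquad e_i'=F_i^*.$$

This is a stage. Condition (S1) is immediate. For (S2), work outside $\pi^{-1}(\mathcal B)$. The functions $\varphi_1\circ\pi$, $-\varphi_2\circ\pi$ and $\varphi_3\circ\pi$ do not decrease along $X^0$. The first and last do not decrease along $Y^*$, and the second is stationary along $Y^*$ where $y_2'$ is active. Where $y_j'$ and $y_k'$ are active, $\pi$ takes values near $\Gamma_i$. There $X'=F_i^*$, and $N_i'$ is a positive multiple of $\widehat F_i$.

Moreover $Q'\subset Q$ and $X'=X$ outside $Q$. The field $X'$ on $Q$, and the $e_i'$ on $Q'$, are convex combinations of the $e_i$. We record two further properties.

\medskip
(a) {\it Given $\delta>0$, we can arrange the following. If $dt(X'')=1$ and $X''=X'$ outside $Q'$, then trajectories of $X''$ and $X'$ with the same initial point stay $\delta$-close in $\R^3$ for $|t|\le1$.}

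Consider the trajectory of the fixed field $E_2^*$ through a point of the discrete set $\pi^{-1}(\mathcal V)\subset\R^3$, for $|t|\le1$. Its image under $\pi$ moves monotonically along $\Gamma_2$, and $\ell_2$ changes by less than $1/8$ by the choice of $\eps$. So it meets no other point of $\pi^{-1}(\mathcal V)$, and $X'=E_2^*+O(\nu)$ on a fixed neighbourhood of it.

The trajectories of $X'$ and $X''$ coincide until they enter a component of $Q'$. Since $dt=1$, they have left that small component for good after a short time, and then both follow $X'$. By Gronwall's inequality both stay close to the trajectory of $E_2^*$, if $\nu$ and $\mathcal B'$ are small. This proves (a).

\medskip
(b) {\it Each base vertex of the inner triangle lies in the rotation set of some such $X''$.}

For $i=1$ or $3$, change the partition of unity inside $\mathcal B$ so that $\chi_i=1$ near all of $\Gamma_i$. Then $\pi^{-1}(\Gamma_i)$ is a finite union of closed orbits. Its total homology class is dual to $[d\varphi_j\wedge d\varphi_k]$, so it is a positive multiple of that vertex. Convexity gives (b).

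\medskip
{\bf The limit.} Build stages $X_k,Q_k$ with apexes $u_k$, with $\eps\to0$ and with $\delta=2^{-k}$ in (a). For $m\ge k\ge1$ we have $X_m=X_k$ outside $Q_k$. So the time-one maps and their inverses converge uniformly, and we obtain a homeomorphism $f$ with a lift $\wf$. By (a), (b), (T2) and upper semicontinuity, $[a,b]\subset\rho(\wf)$.

In the first step, take $\chi$ supported so near the curves $\Gamma_i$ that its support misses closed orbits of $X_0$ in both directions $e_1$ and $e_3$. These orbits are never changed afterwards. So $\rho(\wf)$ has interior.

To prove that $\rho(\wf)\subset\mathcal K$, we show the following by induction on $k$. Any covector $\xi$ which is non-negative on $\mathcal K\cup\{u_k\}$ is the class of a closed form that is non-negative on $X_k$ and on the frame of stage $k$.

For $k=0$, take $\xi$ itself. Now let $\xi$ be non-negative on $\mathcal K\cup\{u_{k+1}\}$. If $\xi(u_k)\ge0$, the form of stage $k$ serves. Otherwise, by (T1), $\xi$ is a non-negative combination of $\xi_1,-\xi_2,\xi_3$, so $\pi^*\xi$ is non-negative on $X^0$. It is also non-negative on the $F_i^*$, because $\xi\ge0$ on the outer triangle. This completes the induction.

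Such a form is non-negative on all later fields, so $\xi\ge0$ on $\rho(\wf)$. Since the $u_k$ accumulate only on $[a,b]$, this applies to every covector that is positive on $\mathcal K$. Hence $\rho(\wf)\subset\mathcal K$, and part 2 is proved.

\medskip
{\bf Deviations.} In part 1, (T3) lets us choose $\eps$ at the $k$-th step so that also
\begin{equation}\label{long}
s(u-a)/\ell_2(u)>k+2(1+|a|)\,\|\pi-\mathrm{id}\|.
\end{equation}
Suppose that some orbit of $f$ has bounded deviation from $a$. By (a), there is $C$ such that for every $N$ and all large $m$, some trajectory of $X_m$ has deviation at most $C$ on $[0,N]$.

Fix a step $k>2C+1$. Along such a trajectory, consider the lifted functions $x_i=\varphi_i\circ\pi$ of that step. The functions $x_1$ and $x_3$ do not decrease. The function $x_2$ can reach an integer $n$ for the first time only inside $Q'$. At that moment $\pi$ is very close to the point of $\mathcal V$ where $(\varphi_1,\varphi_2,\varphi_3)=(n_1,n,n_3)$, for integers $n_1,n_3$ which do not decrease with $n$.

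Over $[0,N]$, the function $x_2$ increases by $N(\ell_2-\ell_1-\ell_3)(a)+O(1)$, while $x_1+x_3$ increases by $N(\ell_1+\ell_3)(a)+O(1)$. By (T3), if $N$ is large, two consecutive values of $n$ have the same $n_1$ and $n_3$. The two corresponding points of $\mathcal V$ differ by $E_2=(u,1)/\ell_2(u)$. By (\ref{long}), the deviation changes by more than $k-1>2C$ between these two moments. This contradiction proves part 1. $\Box$

\end{document}
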